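\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ov}{\overline}


\title{\normalsize{\bf ON THE UNIVERSAL THEORY OF A FREE SOLUBLE GROUP\\ OF DERIVED LENGTH THREE}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the universal theory of a free soluble group of derived length three is undecidable (Theorem A). This is the length left open by the unconditional results of Chapuis and Romanovskii. More generally, let $N$ be a proper nontrivial verbal subgroup of a nonabelian free group $F$ with $F/N$ torsion-free, let $p$ be zero or a prime, and put $M=N'N^p$. We show that $F/V$ has undecidable universal theory for every normal subgroup $V$ between $M'$ and $[M,N]M^p$ (Theorem B). We also obtain undecidability for free polynilpotent groups (Theorem C). Together with earlier results, this shows that among the non-nilpotent free polynilpotent groups only the metabelian ones have decidable universal theory.
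\end{abstract}

\section{Introduction}

A universal sentence about groups has the form $\forall x_1\dots\forall x_n\,\psi$, where $\psi$ is a Boolean combination of equations $w(x_1,\dots,x_n)=1$. No constants are allowed in the words $w$. The universal theory of a group $G$ is the set of universal sentences true in $G$. It is decidable precisely when there is an algorithm that recognizes whether a finite system of equations and inequations without constants has a solution in $G$.

Mal'cev \cite{mal} showed that nonabelian free soluble groups have undecidable elementary theory. Equations with constants are undecidable already in free metabelian groups, by a theorem of Roman'kov \cite{rom}. For the universal theory the answer depends on the derived length, and the following results are known.

\begin{itemize}
\item[$(i)$] The universal theory of a free metabelian group is decidable (Chapuis \cite{ch1}).
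\item[$(ii)$] If the universal theory of a free soluble group of derived length at least three is decidable, then so is Hilbert's tenth problem over $\Q$ (Chapuis \cite{ch2}).
\item[$(iii)$] The universal theory of a free soluble group of derived length at least four is undecidable (Romanovskii \cite{rsk}).
\end{itemize}

As far as we know, the conditional statement $(ii)$ was all that had been proved for derived length three. We settle this case without reference to Hilbert's tenth problem over $\Q$. The proof applies to the larger lengths too, and so gives a new proof of $(iii)$.

\begin{thmA}
A free soluble group of derived length at least three has undecidable universal theory.
\end{thmA}

This is a special case of the next theorem. We write $H^p$ for the subgroup generated by the $p$-th powers of the elements of $H$, so that $H^0=1$.

\begin{thmB}
Let $F$ be a nonabelian free group and $N$ a verbal subgroup such that $1\neq N\neq F$ and $F/N$ is torsion-free. Let $p$ be zero or a prime, and put $M=N'N^p$. If $V$ is a normal subgroup of $F$ with
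$$M'\leq V\leq [M,N]M^p,$$
then $F/V$ has undecidable universal theory.
\end{thmB}

Denote by $\mathfrak A$, $\mathfrak A_p$ and $\mathfrak N_c$ the varieties of abelian groups, of abelian groups of exponent dividing $p$, and of nilpotent groups of class at most $c$. The product $\mathfrak U\mathfrak V$ consists of the groups having a normal subgroup in $\mathfrak U$ with quotient in $\mathfrak V$.

For $N=F'$ and $p=0$, Theorem B covers the noncyclic free groups of every variety between $\mathfrak N_2\mathfrak A$ and $\mathfrak A^3$. For $N=F'$ and $p$ a prime, it covers those of $\mathfrak A\mathfrak A_p\mathfrak A$ and $\mathfrak A_p\mathfrak A_p\mathfrak A$. The undecidability of Hilbert's tenth problem over $\Q$ would give another route to Theorem A through $(ii)$. When $p$ is a prime, however, the field that our proof finds in the group has characteristic $p$, and rational arithmetic plays no part.

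Timoshenko \cite{tim} proved that a noncyclic free group of the polynilpotent variety $\mathfrak N_{c_1}\cdots\mathfrak N_{c_s}$ has undecidable universal theory if $s\geq2$ and $c_s\geq 2$. Our last theorem allows $c_s=1$.

\begin{thmC}
Let $c_1,\dots,c_s$ be positive integers, where either $s\geq 3$, or $s=2$ and $c_1\geq 2$. Then every noncyclic free group of the variety $\mathfrak N_{c_1}\cdots\mathfrak N_{c_s}$ has undecidable universal theory.
\end{thmC}

The resulting classification is stated in Section 4. There we also show that for derived length three even the set of quasi-identities is undecidable.

The idea of recovering a ring multiplication from commutators goes back to Mal'cev. Here we use it as follows. An element $x\notin N$ turns $N/M$ into a module over a Laurent polynomial ring. Modulo the action of $x$, commutation in $N$ becomes a skew-hermitian form on this module. The equations given by this form are homogeneous, so they determine the product of two rational functions without the help of constants. We then apply the theorems of Denef \cite{den}, Pheidas \cite{phe} and Videla \cite{vid} on rational function fields.

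Our conventions are $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Longer commutators are left-normed, and modules are right modules.

\section{Proof of Theorems A and B}

Let $F,N,p,M,V$ be as in Theorem B, and put $G=F/V$. Set
$$k=\Z/p\Z,\qquad \Lambda=k[t,t^{-1}],$$
and let $K$ be the field of fractions of $\Lambda$. Thus $K=\Q(t)$ if $p=0$, and $K=\mathbb F_p(t)$ otherwise. A bar denotes the automorphism of $K$ that sends $t$ to $t^{-1}$.

The following theorem is due to Denef \cite{den} for $p=0$, to Pheidas \cite{phe} for odd $p$, and to Videla \cite{vid} for $p=2$.

\begin{thm}\label{h10}
No algorithm decides whether a finite system of polynomial equations with coefficients in $k[t]$ has a solution in $K$.
\end{thm}

Call a finite system in unknowns $z_1,\dots,z_n$ {\em elementary} if each of its equations has one of the forms
$$z_i=1,\qquad z_i=t,\qquad z_i+z_j=z_l,\qquad z_iz_j=z_l.$$
By introducing unknowns for intermediate results, any system can be effectively replaced by an elementary one that is solvable in $K$ exactly when the original one is. So Theorem \ref{h10} holds for elementary systems.

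Write $B$ for the abelian group $N/M$, on which $F/N$ acts by conjugation. Given $x\in F\setminus N$, we regard $B$ as a $\Lambda$-module on which $t$ acts as $x$.

\begin{lem}\label{tf}
For every $x\in F\setminus N$ the $\Lambda$-module $B$ is torsion-free. In particular, if $b\in N\setminus M$, then $[b,x]\notin M$.
\end{lem}

\begin{proof}
Put $\Pi=F/N$. By the Magnus embedding (see \cite[Chapter 3]{gru}), $N/N'$ is the kernel of a homomorphism from a free $\Z\Pi$-module onto the augmentation ideal of $\Z\Pi$. That ideal is free as an abelian group, so the sequence remains exact on tensoring with $k$. Hence $B$ embeds in a free $k\Pi$-module. Since $xN$ has infinite order, $k\Pi$ is a free module over $k\langle xN\rangle\cong\Lambda$, and the first assertion follows. For the second, note that the image of $[b,x]$ in $B$ is the image of $b$ multiplied by $t-1$.
\end{proof}

Thus $B$ embeds in the vector space $B\otimes_\Lambda K$. It follows that each nonzero element of $B$ is sent to $1$ by some $\Lambda$-linear map $f\colon B\to K$. For such a map and for $g\in N$ we write $f(g)$ in place of $f(gM)$. Then $f(g^x)=tf(g)$.

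\begin{lem}\label{form}
Let $x\in F\setminus N$ and let $f\colon B\to K$ be $\Lambda$-linear. There is a homomorphism $\tau_f$ from $M$ to the additive group of $K$ such that
\begin{itemize}
\item[$(i)$] $\tau_f([g,h])=f(g)\ov{f(h)}-f(h)\ov{f(g)}$ for all $g,h\in N$;
\item[$(ii)$] $\tau_f([m,x])=0$ for all $m\in M$;
\item[$(iii)$] $\tau_f$ vanishes on $[M,N]M^p$, and hence on $V$.
\end{itemize}
\end{lem}

\begin{proof}
Let $I$ be the augmentation ideal of the group ring $kN$. The map $gM\mapsto(g-1)+I^2$ identifies $B$ with $I/I^2$. Since $N$ is free, multiplication identifies $B\otimes_kB$ with $I^2/I^3$ (see \cite[Chapter 5]{mks}). Both identifications commute with conjugation by $x$.

If $m\in M$, then $m-1\in I^2$. Thus $\tau(m)=(m-1)+I^3$ defines a map $\tau\colon M\to B\otimes_kB$. It is a homomorphism, because $(m-1)(m'-1)\in I^4$ for $m,m'\in M$, and it commutes with the action of $x$. For $g,h\in N$ we have
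$$[g,h]-1=g^{-1}h^{-1}\bigl((g-1)(h-1)-(h-1)(g-1)\bigr),$$
whence $\tau([g,h])=gM\otimes hM-hM\otimes gM$.

Let $\tau_f$ be $\tau$ followed by the $k$-linear map
$$B\otimes_kB\to K,\qquad u\otimes u'\mapsto f(u)\ov{f(u')}.$$
Then $(i)$ holds. The displayed map is invariant under the diagonal action of $x$, since $t\bar t=1$. So $\tau_f(m^x)=\tau_f(m)$, which is $(ii)$. Finally, $\tau_f$ vanishes on $[M,N]$ by $(i)$, and on $M^p$ because $K$ has characteristic $p$.
\end{proof}

As a first application, we obtain equations that recognize $M$ and $N$.

\begin{lem}\label{test}
Let $x\in F\setminus N$ and $b\in N\setminus M$.
\begin{itemize}
\item[$(i)$] An element $h\in N$ lies in $M$ if and only if $[h,h^x]\in V$.
\item[$(ii)$] An element $g\in F$ lies in $N$ if and only if $\bigl[[b,g],[b,g]^x\bigr]\in V$.
\end{itemize}
\end{lem}

\begin{proof}
If $h\in M$, then $[h,h^x]\in M'\leq V$. If $h\in N\setminus M$, choose $f$ with $f(h)=1$. Then $\tau_f([h,h^x])=t^{-1}-t\neq0$, so $[h,h^x]\notin V$. This proves $(i)$.

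The element $[b,g]$ always lies in $N$. It lies in $M$ when $g\in N$, and by Lemma \ref{tf} it does not when $g\notin N$. So $(ii)$ follows from $(i)$.
\end{proof}

Lemma \ref{form} will convert equations in $G$ into equations in $K$. To go in the opposite direction we work in the free group $E$ on two letters $\xi,\eta$. Let $E_0$ be the normal closure of $\eta$ in $E$, and put $M_0=E_0'E_0^p$. The group $E_0$ is free on the elements $\eta^{\xi^j}$ with $j\in\Z$. We identify $E_0/M_0$ with $\Lambda$ by sending $\eta^{\xi^j}$ to $t^j$.

The first step in the next proof is a standard way of collecting commutators in an abelian normal subgroup (compare Rhemtulla \cite{rhe}).

\begin{lem}\label{lift}
Let $g_1,g_2,g_3,g_4\in E_0$ have images $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ in $\Lambda$, and suppose that $\alpha_1\ov{\alpha_2}=\alpha_3\ov{\alpha_4}$. Then there exist $m,m'\in M_0$ such that
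$$[g_1,g_2][g_3,g_4]^{-1}\equiv[m,\xi][m',\eta]\pmod{M_0'}.$$
\end{lem}

\begin{proof}
Put $C=[M_0,E]$, and consider the $\Z E$-module $A=M_0/M_0'$. The augmentation ideal of $\Z E$ equals $\Z E(\xi-1)+\Z E(\eta-1)$. Therefore
$$C/M_0'=A(\xi-1)+A(\eta-1).$$
In other words, every element of $C$ is congruent modulo $M_0'$ to a product $[m,\xi][m',\eta]$ with $m,m'\in M_0$. It is thus enough to show that $[g_1,g_2]\equiv[g_3,g_4]$ modulo $C$.

The subgroup $M_0/C$ is central in $E/C$ and contains $E_0'C/C$. So commutation in $E_0$ induces a biadditive map
$$\beta\colon\Lambda\times\Lambda\to M_0/C.$$
Its values are fixed by $\xi$, which gives $\beta(t\alpha,t\alpha')=\beta(\alpha,\alpha')$. Hence $\beta(t^i,t^j)=\beta(t^{i-j},1)$ for all integers $i,j$. By biadditivity,
$$\beta(\alpha,\alpha')=\beta(\alpha\ov{\alpha'},1)\qquad\text{for all }\alpha,\alpha'\in\Lambda.$$
The hypothesis now yields $\beta(\alpha_1,\alpha_2)=\beta(\alpha_3,\alpha_4)$.
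\end{proof}

We now write down the sentences used in the reduction. Since $N$ is a nontrivial free group, $N\neq M$. Since $N$ is verbal, there is a word $v=v(y_1,\dots,y_r)$ all of whose values in $F$ lie in $N$ and some value of which lies outside $M$. Fix such a word.

In the formulas below, $x,d,y_1,\dots,y_r$ are variables and $b$ abbreviates $v(y_1,\dots,y_r)$. Let
$$\mu(h)\ \text{ be the equation }\ [h,h^x]=1,\qquad \nu(g)\ \text{ be the equation }\ \mu([b,g]).$$
Let $\pi(g_1,g_2,g_3,g_4)$ be the conjunction, over $j=0$ and $j=1$, of the formulas
\begin{multline*}
\exists m\,\exists m'\ \Bigl(\nu(m)\wedge\mu(m)\wedge\nu(m')\wedge\mu(m')\\
\wedge\ [g_1^{x^j},g_2][g_3^{x^j},g_4]^{-1}=[m,x][m',d]\Bigr).
\end{multline*}

Let $S$ be an elementary system in $z_1,\dots,z_n$. Define $\Phi_S$ to be the sentence asserting the existence of elements
$$y_1,\dots,y_r,\ x,\ d,\ e,\ u_1,\dots,u_n,\ u_1',\dots,u_n'$$
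that satisfy the following conditions.
\begin{itemize}
\item[(1)] $\neg\mu([b,x])$ and $\neg\mu(e)$.
\item[(2)] $\nu(d)$, $\nu(e)$, and $\nu(u_i)$, $\nu(u_i')$ for every $i$.
\item[(3)] $\pi(u_i,e,e,u_i')$ for every $i$.
\item[(4)] For each equation of $S$, the corresponding formula in this table:
$$\begin{array}{l|l}
z_i=1&\mu(u_ie^{-1})\\[2pt]
z_i=t&\mu\bigl(u_i(e^x)^{-1}\bigr)\\[2pt]
z_i+z_j=z_l&\mu(u_iu_ju_l^{-1})\\[2pt]
z_iz_j=z_l&\pi(u_i,u_j',u_l,e).
\end{array}$$
\end{itemize}
The formula $\pi$ is never negated, so $\Phi_S$ is an existential sentence. It has no constants and is computable from $S$.

\begin{pro}\label{red}
The system $S$ has a solution in $K$ if and only if $\Phi_S$ holds in $G$.
\end{pro}

\begin{proof}
Suppose that $\Phi_S$ holds in $G$. Lift all the witnesses to $F$, and read equations as congruences modulo $V$.

We have $b\in N$ by the choice of $v$. Since $M'\leq V$, condition (1) shows that neither $[b,x]$ nor $e$ lies in $M$. As $[b,x]\notin M$, we must have $b\notin M$ and $x\notin N$. Lemma \ref{test} therefore applies: $\nu(g)$ means that $g\in N$, and for $h\in N$ the formula $\mu(h)$ means that $h\in M$. By (2), the elements $d,e,u_i,u_i'$ lie in $N$. Choose a $\Lambda$-linear map $f\colon B\to K$ with $f(e)=1$.

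We claim that for $g_1,g_2,g_3,g_4\in N$ the formula $\pi(g_1,g_2,g_3,g_4)$ implies
\begin{equation}\label{prod}
f(g_1)\ov{f(g_2)}=f(g_3)\ov{f(g_4)}.\tag{$*$}
\end{equation}
Let $\sigma$ be the left side of \eqref{prod} minus the right side. The witnesses $m,m'$ in $\pi$ lie in $M$, and $d\in N$. By Lemma \ref{form}, the map $\tau_f$ vanishes on $[m,x]$, on $[m',d]$ and on $V$. Applying it to the last equation in $\pi$, we obtain
$$t^j\sigma=\ov{t^j\sigma}\qquad(j=0,1).$$
So $\sigma=\bar\sigma$ and $(t-t^{-1})\sigma=0$. Hence $\sigma=0$, as claimed.

Put $z_i=f(u_i)$. By (3) and \eqref{prod} we have $\ov{f(u_i')}=z_i$. The first three rows of the table in (4) show that the $z_i$ satisfy the equations of $S$ of the first three forms. The fourth row and \eqref{prod} give
$$z_iz_j=f(u_i)\ov{f(u_j')}=f(u_l)\ov{f(e)}=z_l.$$
Thus $z_1,\dots,z_n$ is a solution of $S$.

Conversely, let $z_1,\dots,z_n\in K$ be a solution of $S$. Choose a nonzero $\delta\in\Lambda$ such that all the elements $\delta z_i$ and $\delta\ov{z_i}$ lie in $\Lambda$. Choose $y_1,\dots,y_r\in F$ with $b\notin M$, take any $x\in F\setminus N$, and put $d=b$.

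Let $\theta\colon E\to F$ be the homomorphism with $\theta(\xi)=x$ and $\theta(\eta)=d$. Then
$$\theta(E_0)\leq N,\qquad\theta(M_0)\leq M,\qquad\theta(M_0')\leq V.$$
Pick elements of $E_0$ whose images in $\Lambda$ are $\delta$, $\delta z_i$ and $\delta\ov{z_i}$. Let $e$, $u_i$ and $u_i'$ be their respective images under $\theta$.

The image of $e$ in $B$ is the image of $d$ multiplied by $\delta$. So Lemma \ref{tf} shows that $e\notin M$ and $[b,x]\notin M$. Conditions (1) and (2) now follow from Lemma \ref{test}. The elements tested in the first three rows of (4) belong to $\theta(M_0)$, so these conditions hold as well.

It remains to check the occurrences of $\pi$. We have
$$(\delta z_i)\,\bar\delta=\delta\,\ov{(\delta\ov{z_i})}$$
for every $i$, and
$$(\delta z_i)\,\ov{(\delta\ov{z_j})}=(\delta z_l)\,\bar\delta$$
whenever $z_iz_j=z_l$. Both equalities remain true when the first factor on each side is multiplied by $t$. Hence Lemma \ref{lift} applies to both parts of each formula $\pi$ in (3) and (4). The images under $\theta$ of the elements $m,m'$ that it provides lie in $M$, and are the required witnesses. So $\Phi_S$ holds in $G$.
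\end{proof}

\begin{proof}[\bf Proof of Theorem B]
The negation of $\Phi_S$ is a universal sentence. By Proposition \ref{red}, an algorithm for the universal theory of $G$ would decide the solvability of elementary systems in $K$. This contradicts Theorem \ref{h10}.
\end{proof}

\begin{proof}[\bf Proof of Theorem A]
Write the group as $F/F^{(\ell)}$, where $F$ is a nonabelian free group and $\ell\geq3$. The verbal subgroup $N=F^{(\ell-2)}$ is proper and nontrivial. The quotient $F/N$ is torsion-free, because the factors of its derived series are free abelian. Apply Theorem B with $p=0$ and $V=N''=F^{(\ell)}$.
\end{proof}

\section{Proof of Theorem C}

The following lemma allows us to move down a polynilpotent series one step at a time.

\begin{lem}\label{step}
Let $F$ be a nonabelian free group and $R$ a verbal subgroup such that $1\neq R\neq F$ and $F/R$ is torsion-free. Let $c\geq1$. If $F/\gamma_c(R)$ has undecidable universal theory, then so does $F/\gamma_{c+1}(R)$.
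\end{lem}

\begin{proof}
The group $R$ is free and nonabelian. By the theorem of Magnus and Witt \cite[Chapter 5]{mks},
$$L=\bigoplus_{j\geq1}\gamma_j(R)/\gamma_{j+1}(R)$$
is the free Lie ring on $R/R'$. It is torsion-free, and any two commuting elements of $L$ are linearly dependent.

For $a,a'\in R$ put $\kappa(a,a')=[a,a',\dots,a']$, where $a'$ occurs $c-1$ times. When $c=1$, the condition $\kappa(a,a')\notin\gamma_{c+1}(R)$ says that $a\notin R'$. When $c\geq2$, it holds exactly when the images of $a$ and $a'$ in $R/R'$ are linearly independent.

Assume that $\kappa(a,a')\notin\gamma_{c+1}(R)$. We claim that for every $g\in F$,
\begin{equation}\label{cent}
g\in\gamma_c(R)\quad\Longleftrightarrow\quad[g,a]\in\gamma_{c+1}(R)\ \text{ and }\ [g,a']\in\gamma_{c+1}(R).\tag{$**$}
\end{equation}
The implication from left to right is clear. Suppose that the right side holds. Then $a\notin R'$ and $[a,g]\in R'$, so $g\in R$ by Lemma \ref{tf}, applied with $N=R$ and $p=0$. This proves the claim for $c=1$.

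Now let $c\geq2$, and suppose that $g\in\gamma_j(R)\setminus\gamma_{j+1}(R)$ for some $j<c$. Then $g$ represents a nonzero element of $L$ of degree $j$ that commutes with the images of both $a$ and $a'$. These images are therefore linearly dependent, a contradiction. The claim follows.

The free abelian group $R/R'$ has rank at least two and is generated by images of values of the words that define $R$. So we can fix two such words $v,v'$, in disjoint sets of variables, having values $a,a'$ that are linearly independent modulo $R'$.

Given an existential sentence $\Psi$, form a sentence $\Psi^*$ as follows. Quantify the variables of $v$ and $v'$ existentially, and add the condition $\kappa(v,v')\neq1$. Then replace each atomic formula $w=1$ of $\Psi$ by
$$[w,v]=1\ \wedge\ [w,v']=1.$$
The sentence $\Psi^*$ is existential and computable from $\Psi$. All values of $v$ and $v'$ lie in $R$, and the added condition can be satisfied in $F/\gamma_{c+1}(R)$. By \eqref{cent}, the sentence $\Psi^*$ holds in $F/\gamma_{c+1}(R)$ if and only if $\Psi$ holds in $F/\gamma_c(R)$.
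\end{proof}

\begin{proof}[\bf Proof of Theorem C]
Let $F$ be a nonabelian free group. Put
$$R_{s+1}=F,\qquad R_i=\gamma_{c_i+1}(R_{i+1})\quad(1\leq i\leq s).$$
The group in question is $F/R_1$. For $i\leq s$ the subgroup $R_i$ is verbal, proper and nontrivial. Moreover $F/R_i$ is torsion-free, since it has a finite series with free abelian factors. Set $N=R_s$.

Suppose that $c_{s-1}\geq2$. By Theorem B with $p=0$, the group $F/\gamma_3(N)$ has undecidable universal theory. Repeated use of Lemma \ref{step} with $R=N$ gives the same conclusion for $F/R_{s-1}$.

Suppose instead that $c_{s-1}=1$. Then $s\geq3$ and $R_{s-1}=N'$. Theorem B applies to $F/N''=F/\gamma_2(R_{s-1})$, and repeated use of Lemma \ref{step} with $R=R_{s-1}$ gives undecidability for $F/R_{s-2}$.

Finally, let $1\leq i<s$. If $F/R_{i+1}=F/\gamma_1(R_{i+1})$ has undecidable universal theory, then $c_i$ applications of Lemma \ref{step} show that $F/R_i$ does too. In both cases we arrive at $F/R_1$.
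\end{proof}

\section{Concluding remarks}

The varieties $\mathfrak N_{c_1}\cdots\mathfrak N_{c_s}$ with $s\geq2$ that Theorem C does not cover are the varieties $\mathfrak A\mathfrak N_c$. Their noncyclic free groups have decidable universal theory for $c=1$ by \cite{ch1}, and undecidable universal theory for $c\geq2$ by \cite{tim}. We thus have a complete answer for the non-nilpotent polynilpotent varieties.
\medskip

\noindent{\it Let $s\geq2$. A noncyclic free group of $\mathfrak N_{c_1}\cdots\mathfrak N_{c_s}$ has decidable universal theory if and only if $s=2$ and $c_1=c_2=1$.}
\medskip

The sentence $\Phi_S$ contains two inequations. When $N=F'$, one of them can be dispensed with. Let $b$ abbreviate $[e,x]$ instead of $v(y_1,\dots,y_r)$, and delete $\neg\mu(e)$ from condition (1).

In the first half of the proof of Proposition \ref{red} we still have $b\in N$. The remaining inequation gives $b\notin M$ and $x\notin N$, and $b\notin M$ forces $e\notin M$. In the second half, take any $d\in N\setminus M$ and define $e,u_i,u_i'$ as before. Lemma \ref{tf} shows that $e$, $b$ and $[b,x]$ all lie outside $M$, and the rest of the argument is unchanged.

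The negation of the new sentence is a quasi-identity, that is, a sentence of the form
$$\forall x_1\dots\forall x_n\ (w_1=1\wedge\dots\wedge w_q=1\ \rightarrow\ w=1).$$
In particular we obtain the following sharper form of the main case of Theorem A.
\medskip

\noindent{\it Let $G$ be a free soluble group of derived length three. No algorithm decides, given a finite presentation of a group $H$ and a word in its generators, whether that word is mapped to the identity by every homomorphism from $H$ to $G$.}
\medskip

Theorem B does not apply to $\mathfrak A_q\mathfrak A_p\mathfrak A$ when $p$ and $q$ are distinct primes, because the maps $\tau_f$ of Lemma \ref{form} do not vanish on $M^q$. We do not know whether the noncyclic free groups of these varieties have decidable universal theory.

\end{document}
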